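\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\DeclareMathOperator{\Lim}{Lim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Coarse Geometry of Persistence Diagrams]{Coarse Geometry of Persistence Diagrams and of Planar Wasserstein Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1\le p<\infty$. We prove that neither the space of persistence diagrams with the $p$-Wasserstein distance nor the $p$-Wasserstein space over the plane embeds, coarsely or uniformly, into any Banach space of nontrivial type, any Banach lattice of finite cotype, or any $\CAT$ space. In contrast, the space of $p$-persistence diagrams on a proper metric pair always embeds into a reflexive Banach space.
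\end{abstract}

\subjclass[2020]{51F30, 55N31, 46B85, 53C23, 49Q22}
\keywords{persistence diagram, Wasserstein space, coarse embedding, Rademacher type}
\maketitle

\section{Introduction}

Persistent homology summarizes a data set by a \emph{persistence diagram}, and diagrams are compared by optimal matchings. This leads to the spaces $\DD_p(X,A)$ of diagrams on a metric pair $(X,A)$, which carry the $p$-Wasserstein distance if $p<\infty$ and the bottleneck distance if $p=\infty$. Their basic geometry is developed in \cite{CGGM,CGGMV}. The classical diagrams correspond to the region $\R^2_{\ge0}=\{(x,y):0\le x\le y\}$ and its diagonal $\Delta$. These spaces have no linear structure, and their geodesics and means are not unique \cite{TMMH}. Most statistical methods therefore begin by mapping diagrams into a better behaved space. It is then a basic problem to decide which targets can retain the metric, at least at large scales.

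For the bottleneck distance the answer is as negative as possible. Bubenik and Wagner \cite{BW} showed that $\DD_\infty(\R^2_{\ge0},\Delta)$ contains every bounded separable metric space isometrically (see also \cite{MV}). Much less is known for finite $p$. Diagrams with a bounded number of points embed into Hilbert space \cite{MV,BG}. Wagner \cite{W} proved that the whole space has no coarse embedding into Hilbert space if $p>2$, and the range $1\le p\le2$ is recorded as open in \cite{PW}. Wagner's obstruction is the space $\ell_p$, so it leaves room for embeddings into $L_p$ and other uniformly convex spaces.

The same problem arises in optimal transport, and the two settings are closely related \cite{PW}. Let $\PP_p(\R^n)$ be the $p$-Wasserstein space of probability measures on $\R^n$. The space $\PP_p(\R)$ is isometric to a subset of $L_p$. Andoni, Naor and Neiman \cite{ANN} proved that, for $p>1$, the space $\PP_p(\R^3)$ does not embed coarsely into any Banach space of nontrivial type. This class contains all uniformly convex spaces and even some nonreflexive ones. Their proof draws an arbitrary graph in $\R^3$ without crossings, and it leaves the case of the plane open.

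In this article we settle the planar case, both for measures and for diagrams, and for every $p\in[1,\infty)$. For a map $\Phi$ between metric spaces, put
\[
\omega_\Phi(t)=\sup_{d(a,b)\le t}d(\Phi(a),\Phi(b)),\qquad \rho_\Phi(t)=\inf_{d(a,b)\ge t}d(\Phi(a),\Phi(b)).
\]
We call $\Phi$ \emph{controlled} if $\omega_\Phi(t)<\infty$ for all $t$. It is a \emph{coarse embedding} if, in addition, $\rho_\Phi(t)\to\infty$ as $t\to\infty$. It is a \emph{uniform embedding} if it is uniformly continuous and $\rho_\Phi(t)>0$ for all $t>0$.

\begin{theorem}[Type]\label{thm:type}
Let $1\le p<\infty$. Let $M$ be either $\PP_p(\R^2)$ or the space of finite diagrams in $\DD_p(X,A)$, where $X\setminus A$ contains a bi-Lipschitz copy of $[0,1]^2$. Then every controlled map $\Phi$ from $M$ to a Banach space of nontrivial type satisfies
\[
\rho_\Phi(t)\le2\,\omega_\Phi(s)\qquad\text{for all }s,t>0.
\]
\end{theorem}

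For example, a Lipschitz or H\"older vectorization with values in such a space must send some arbitrarily distant diagrams to arbitrarily close vectors.

Spaces of nonpositive curvature are the other natural targets, since they have unique and stable means. They include Hilbert spaces, hyperbolic spaces, trees, and spaces of positive definite matrices.

\begin{theorem}[Nonpositive curvature]\label{thm:cat}
Let $M$ be as in Theorem~\ref{thm:type}. Then every controlled map $\Phi$ from $M$ to a $\CAT$ space satisfies $\rho_\Phi(t)\le2\,\omega_\Phi(s)$ for all $s,t>0$.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $1\le p<\infty$. Neither $\DD_p(\R^2_{\ge0},\Delta)$ nor $\PP_p(\R^2)$ has a coarse or a uniform embedding into a Banach space of nontrivial type, into a Banach lattice of finite cotype, or into a $\CAT$ space.
\end{corollary}

The hypothesis on $X\setminus A$ cannot be weakened to containing a segment, because sorting the points embeds $\DD_p([0,\infty),\{0\})$ isometrically into $\ell_p$. Nor can one pass from uniformly convex targets to reflexive ones.

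\begin{theorem}[Reflexivity]\label{thm:refl}
If $X$ is proper and $1\le p<\infty$, then $\DD_p(X,A)$ embeds coarsely and uniformly into a reflexive Banach space.
\end{theorem}

This separates the Wasserstein distances from the bottleneck distance, for which no such embedding of the classical space exists, by \cite{BW} and the work of Kalton \cite{K}.

Let us compare these results with earlier work. For $p=1$ and Hilbert targets, non-embeddability can be extracted from the theorem of Naor and Schechtman \cite{NS} on planar earthmover distance together with \cite{AKR}. See \cite{GO} for recent bounds on the $L_1$-distortion. For $p>2$, coarse non-embeddability into $\CAT$ spaces follows from \cite{W} and \cite{EMN}. To our knowledge, Theorem~\ref{thm:type} is new for every finite $p$, already for uniformly convex targets, and Theorem~\ref{thm:cat} is new for $p\le2$. The arguments of \cite{ANN,BW} show that the space in question contains all finite metric spaces, at least coarsely. We do not decide whether this holds for $\PP_p(\R^2)$ or $\DD_p(\R^2_{\ge0},\Delta)$.

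Our obstruction is of a different kind. We first reduce to isometric actions of the additive group of planar measures of total mass zero. This step combines the chains of points used in \cite{ANN} with a well-known averaging argument \cite{AMM,NP}. We then construct a sum of $k$ measures, depending on $2k$ scales, whose transportation norm is at most $4/\sqrt k$ for one ordering of the scales and at least $1/2$ for another. The construction is modelled on the transportation cost spaces of diamond graphs \cite{DKO}. Exchanging the order of limits is a classical obstruction to embeddings \cite{R,K}, but it is not permitted in a nonreflexive space. We show instead that the error it produces is nilpotent, using an argument of Davis, Johnson and Lindenstrauss \cite{DJL}. Boundedness then forces the error to vanish. The smoothing in Lemma~\ref{lem:smooth} and the iterated midpoints in Section~\ref{s:cat} adapt ideas from the proofs of metric cotype in \cite{MN} and \cite{EMN}.

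Section~\ref{s:prelim} fixes notation. Section~\ref{s:actions} contains the reduction to actions, and Section~\ref{s:flows} the planar construction. Theorem~\ref{thm:type} is proved in Section~\ref{s:type}, Theorem~\ref{thm:cat} and Corollary~\ref{cor:main} in Section~\ref{s:cat}, and Theorem~\ref{thm:refl} in Section~\ref{s:refl}.

\section{Preliminaries}\label{s:prelim}

We follow \cite{CGGM,CGGMV} for diagrams, \cite{DJT,LT} for Banach spaces, and \cite{BH} for $\CAT$ spaces. From now on, $1\le p<\infty$.

\begin{defn}
A \emph{metric pair} $(X,A)$ is a metric space $X$ with a non-empty closed subset $A$. A \emph{diagram} is a countable multiset in $X$, points of $A$ being ignored. The space $\DD_p(X,A)$ consists of the diagrams $\sigma$ with $|\sigma|^p:=\sum_{x\in\sigma}d(x,A)^p<\infty$. The number $d_p(\sigma,\tau)^p$ is the infimal cost of a partial matching between $\sigma$ and $\tau$, where a matched pair $(x,y)$ costs $d(x,y)^p$ and an unmatched point $x$ costs $d(x,A)^p$.
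\end{defn}

The symbol $\EE$ denotes the average over all signs $\eps\in\{\pm1\}^n$.

\begin{defn}
A Banach space $E$ has \emph{type} $q\in(1,2]$ if there is a constant $C$ such that
\begin{equation}\label{eq:type}
\EE\Big\|\sum_{i=1}^n\eps_iv_i\Big\|^q\le C\sum_{i=1}^n\|v_i\|^q
\end{equation}
for all $n$ and all $v_1,\dots,v_n\in E$. It has \emph{nontrivial type} if this holds for some $q$. For any seminormed space $E$, let $\beta_n(E)$ be the supremum of $\frac1n\EE\|\sum_{i\le n}\eps_iv_i\|$ over all $v_i$ with $\|v_i\|\le1$.
\end{defn}

We use two known facts about a space $E$ of type $q>1$.
\begin{enumerate}
\item[(T1)] The dual $E^*$ has nontrivial type \cite[Chapter 13]{DJT}. Hence $\beta_n(E)\to0$ and $\beta_n(E^*)\to0$.
\item[(T2)] The space $E$ has Enflo type $q$ \cite{IHV}. In particular, there is a constant $C_E$ with the following property. If $f\colon\{\pm1\}^n\to E$ changes by at most $R$ when one sign is changed, then $\|f(\eps)-f(-\eps)\|\le C_En^{1/q}R$ for some $\eps$.
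\end{enumerate}
Every $f\colon\{\pm1\}^n\to E$ also satisfies
\begin{equation}\label{eq:rad}
\sum_{i=1}^n\|\EE\,\eps_if(\eps)\|\le n\,\beta_n(E^*)\max_\eps\|f(\eps)\|.
\end{equation}
Indeed, the left-hand side equals $\EE\,(\sum_i\eps_i\ell_i)(f(\eps))$ for suitable norming functionals $\ell_i$.

The only property of $\CAT$ spaces that we need is that, for any two points $a,b$, there is a point $m$ (their midpoint) such that
\begin{equation}\label{eq:CN}
d(w,m)^2+\tfrac14d(a,b)^2\le\tfrac12d(w,a)^2+\tfrac12d(w,b)^2\qquad\text{for all }w.
\end{equation}

Fix a non-principal ultrafilter on $\NN=\{1,2,\dots\}$, and write $\lim_n$ for the corresponding ultralimit. For a bounded real function $g$ of an \emph{ordered} list of variables $n_1,\dots,n_r$, put
\[
\Lim g=\lim_{n_1}\lim_{n_2}\cdots\lim_{n_r}g(n_1,\dots,n_r).
\]
This operation is linear and monotone, and it commutes with continuous functions of finitely many arguments. Inserting a variable on which $g$ does not depend has no effect. For any fixed $n_0$, only the values of $g$ at tuples with $n_0<n_1<\dots<n_r$ matter.

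\section{Reduction to isometric actions}\label{s:actions}

Equip $Q=[0,1]^2$ with the $\ell_1$-distance. Let $V$ be the $\Q$-vector space of finite rational combinations of Dirac masses at rational points of $Q$ which have total mass zero. Put
\[
\|x\|=\sup\Big\{\int\varphi\,dx\ :\ \varphi\colon Q\to\R\text{ is $1$-Lipschitz}\Big\}.
\]
By Kantorovich duality, $\|x\|$ is the cost of transporting $x^+$ to $x^-$. If $x$ has integer coefficients, this cost is attained by a bijection between the corresponding multisets. Note that $V$ is countable.

\begin{lem}\label{lem:transfer}
Let $M$ be as in Theorem~\ref{thm:type}. There is $C\ge1$ such that every finite set $D\subset V$ admits a map $x\mapsto\sigma_x$ into $M$ with
\[
C^{-1}\|x-y\|\le d(\sigma_x,\sigma_y)^p\le C\|x-y\|\qquad(x,y\in D).
\]
\end{lem}

\begin{proof}
Choose $n$ so that all elements of $D$ are supported on the grid $G=\{0,\frac1n,\dots,1\}^2$, and let $a\in\NN$ be a common denominator of their coefficients. For a large integer $B$, let $S_x$ be the multiset which has multiplicity $B+a\,x(\{g\})$ at each $g\in G$. These multisets have the same cardinality. Let $c(x,y)$ be the least value of $\sum|g-g'|^p$ over all bijections $g\mapsto g'$ from $S_x$ to $S_y$. We claim that
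\[
c(x,y)=an^{1-p}\|x-y\|.
\]
The lower bound holds because $|g-g'|^p\ge n^{1-p}|g-g'|$ on $G$. For the upper bound, match the positive and negative parts of $a(x-y)$ optimally, and join the matched points by shortest grid paths. These paths have $an\|x-y\|$ steps in total. For each step, move one point of $S_x$ along that step. If $B$ is large, different steps can use different points. The result is $S_y$, and each step costs $n^{-p}$. This proves the claim.

Let $\iota\colon Q\to X\setminus A$ be $\Lambda$-bi-Lipschitz, put $\theta=(n^{p-1}/a)^{1/p}$, and let $\sigma_x=\iota(\theta S_x)$. The compact set $\iota(Q)$ has positive distance from $A$. By taking $a$ large, we may assume that $\theta\le1$ and that $\iota(\theta Q)$ has diameter less than this distance. Then it never pays to leave points unmatched, so $d_p(\sigma_x,\sigma_y)^p$ is within a factor $\Lambda^p$ of $\theta^pc(x,y)=\|x-y\|$.

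If $M=\PP_p(\R^2)$, let $\sigma_x$ be the uniform probability measure on the multiset $\theta S_x$, where now $\theta^p=B|G|n^{p-1}/a$.
\end{proof}

Suppose that the additive group $V$ acts by isometries on a pseudometric space with basepoint $z$. We write
\[
\omega(t)=\sup_{\|x\|\le t}d(x\cdot z,z),\qquad\rho(t)=\inf_{\|x\|\ge t}d(x\cdot z,z),
\]
and call the action \emph{controlled} if $\omega$ is finite. Actions on Banach spaces will always be affine, with basepoint $0$.

\begin{prop}\label{prop:action}
Let $M$ be as in Theorem~\ref{thm:type} and let $\Phi\colon M\to Y$ be controlled, where $Y$ is a Banach space of type $q$ or a $\CAT$ space. Then $V$ has a controlled action on a space $Z$ such that
\[
\omega(s^p/C)\le\omega_\Phi(s)\quad\text{and}\quad\rho(Ct^p)\ge\rho_\Phi(t)\qquad(s,t>0).
\]
In the first case $Z$ is a Banach space of type $q$. In the second it is a pseudometric space with the property \eqref{eq:CN}.
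\end{prop}

\begin{proof}
In the second case put $q=2$. Exhaust $V$ by finite sets $D_1\subset D_2\subset\cdots$. Define $z\colon\NN\times V\to Y$ by letting $z(n,\cdot)$ be the composition of $\Phi$ with the map of Lemma~\ref{lem:transfer} on $D_n$, extended arbitrarily to $V$. Since $V$ is abelian, there is a translation-invariant mean $\mathfrak m$ on $\ell_\infty(V)$. Let $Z$ be the set of maps $f\colon\NN\times V\to Y$ for which $\lim_nd(f(n,x),z(n,x))$ is bounded in $x$, and put
\[
d(f,f')^q=\mathfrak m\Big(x\mapsto\lim_nd(f(n,x),f'(n,x))^q\Big).
\]
This is a pseudometric by Minkowski's inequality. For all $x$ and all $y\neq0$, the number $\lim_nd(z(n,x+y),z(n,x))$ lies between $\rho_\Phi((\|y\|/C)^{1/p})$ and $\omega_\Phi((C\|y\|)^{1/p})$. Hence $(y\cdot f)(n,x)=f(n,x+y)$ defines an isometric action on $Z$ with the required bounds.

The inequalities \eqref{eq:type} and \eqref{eq:CN} are linear in the $q$-th powers of distances, so they pass from $Y$ to $Z$, with sums and midpoints taken pointwise. In the first case we finish by making $z$ the origin, dividing by the null vectors, and completing.
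\end{proof}

It therefore suffices, for Theorems~\ref{thm:type} and~\ref{thm:cat}, to prove that $\rho(t)\le2\omega(s)$ for every such action and all $s,t>0$.

\section{Horizontal flows over a Cantor set}\label{s:flows}

A horizontal flow that oscillates with wavelength $\eta$ can be displaced vertically, at almost no cost, by much less than $\eta$. We turn this observation into an exact linear identity.

Let $\eta_n=4^{-n^2}$ for $n\ge0$. Let $\Omega=\{0,1\}^{\NN}$, with the uniform product measure, and put $h(u)=\sum_{i\ge1}u_i\eta_i$. Write $u|n$ for $(u_1,\dots,u_n,0,0,\dots)$. Since $\sum_{i>n}\eta_i\le2\eta_{n+1}$ and $\eta_n\ge4\eta_{n+1}$, we have
\begin{equation}\label{eq:heights}
|h(u)-h(u')|\le2\eta_{n+1}\ \text{ if }u|n=u'|n,\qquad|h(u)-h(u')|\ge2\eta_{n+1}\ \text{ otherwise}.
\end{equation}
Let $\mathcal E_n$ be the space of functions $[0,1)\to\Q$ that are constant on each interval $[i\eta_n,(i+1)\eta_n)$. A function $F\colon\Omega\times[0,1)\to\Q$ has \emph{level at most $n$} if $F(u,\cdot)$ lies in $\mathcal E_n$ and depends only on $u|n$. A \emph{density} is a nonnegative function of finite level with integral $1$. For $n\ge1$, put
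\[
\xi_n(u)=(-1)^{u_n},\qquad r_n(s)=(-1)^{\lfloor s/\eta_n\rfloor}.
\]
The functions $\xi_n,r_n$ with $n>n_0$ are independent random signs, and they are independent of all functions of level at most $n_0$.

\begin{prop}\label{prop:J}
There is a linear map $J$ from the functions of finite level to $V$ with the following properties.
\begin{enumerate}
\item $\|JF\|\le4\|F\|_1$.
\item $J(F\xi_m)=0$ whenever $F$ has level less than $m$.
\item If $F_1,\dots,F_k$ have level at most $m$ and $n_1,\dots,n_k>m$ are distinct, then
\[
\Big\|J\Big(\sum_{j=1}^kF_jr_{n_j}\Big)\Big\|\ge\int_\Omega\max_j\Big|\int_0^1F_j(u,s)\,ds\Big|\,du.
\]
\end{enumerate}
\end{prop}

\begin{proof}
For $f\in\mathcal E_n$ and rational $a\in[0,1]$, let
\[
\partial_af=\sum_if(i\eta_n)\big(\delta_{((i+1)\eta_n,a)}-\delta_{(i\eta_n,a)}\big)\in V.
\]
The integral of a Lipschitz function $\varphi$ against $\partial_af$ is $\int_0^1f(s)\frac{d}{ds}\varphi(s,a)\,ds$. Thus $\partial_af$ does not depend on the choice of $n$, and $\|\partial_af\|\le\|f\|_1$. Moving each atom vertically gives
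\begin{equation}\label{eq:shift}
\|\partial_af-\partial_{a'}f\|\le2|a-a'|\,\|f\|_1/\eta_n.
\end{equation}
Write $f=\sum_{n\ge0}\Delta_nf$, where $\Delta_0f=\int f$ and the $\Delta_nf\in\mathcal E_n$ are the martingale differences of $f$. Then $\|\Delta_nf\|_1\le2\|f\|_1$. Define
\[
[u,f]=\sum_{n\ge0}\partial_{h(u|n)}\Delta_nf,\qquad JF=\int_\Omega[u,F(u,\cdot)]\,du.
\]
If $F$ has level at most $N$, the integrand depends only on $u|N$. So $JF$ is a finite average and lies in $V$, and (2) holds. For $f\in\mathcal E_N$, the estimates \eqref{eq:heights} and \eqref{eq:shift} give
\[
\big\|[u,f]-\partial_{h(u|N)}f\big\|\le8\|f\|_1\sum_{n\ge0}\frac{\eta_{n+1}}{\eta_n}\le3\|f\|_1,
\]
which proves (1).

For (3), choose an index $j(u)$ attaining the maximum, and let $\theta(u)$ be the sign of the corresponding integral. We make both depend only on $u|m$. On $[0,1]\times h(\Omega)$, put
\[
\varphi(s,h(u))=\theta(u)\int_0^sr_{n_{j(u)}}.
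\]
Then $|\varphi|\le\eta_{m+1}$. The values of $\varphi$ at $(s,h(u))$ and $(s',h(u'))$ differ by at most $|s-s'|$ if $u|m=u'|m$, and by at most $2\eta_{m+1}\le|h(u)-h(u')|$ otherwise. Hence $\varphi$ extends to a $1$-Lipschitz function on $Q$. The function $F_j(u,\cdot)r_{n_j}$ equals its own $n_j$-th martingale difference, and $n_j>m$. The integral of $\varphi$ against $J(F_jr_{n_j})$ is therefore
\[
\int_\Omega\theta(u)\int_0^1F_j(u,s)\,r_{n_j}(s)\,r_{n_{j(u)}}(s)\,ds\,du.
\]
The inner integral vanishes unless $j=j(u)$. Summing over $j$ gives (3).
\end{proof}

Let $\CC=\{JF:F\text{ is a density}\}$. This set lies in the ball of radius $4$. Given a density $F$ of level at most $n_0$, an integer $k$ and signs $\eps_1,\dots,\eps_k$, consider the following functions of $2k$ variables $m_1,\dots,m_k,n_1,\dots,n_k\in\NN$:
\begin{equation}\label{eq:y}
P_j=\prod_{i=1}^j(1+\xi_{m_i}),\qquad y_j=\frac{\eps_j}{k}\,J(FP_jr_{n_j}),\qquad y=y_1+\dots+y_k.
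\end{equation}
Note that $y_j$ depends only on $m_1,\dots,m_j$ and $n_j$. The size of $y$ is governed by the order of the variables.

\begin{lem}\label{lem:orders}
The elements \eqref{eq:y} have the following properties.
\begin{enumerate}
\item If $n_0<m_1<n_1<m_2<n_2<\dots<m_k<n_k$, then $\|y\|\le4/\sqrt k$.
\item If $n_0<m_1<\dots<m_k<n_k<\dots<n_1$, then $\|y\|\ge1/2$, $JF+y\in\CC$, and $\|y_j\|\le4/k$ for all $j$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $j\le i<k$, the function $FP_ir_{n_j}$ has level less than $m_{i+1}$. Repeated use of Proposition~\ref{prop:J}(2) gives $J(FP_jr_{n_j})=J(FP_kr_{n_j})$. By independence,
\[
\|y\|\le\frac4k\Big\|FP_k\sum_j\eps_jr_{n_j}\Big\|_1=\frac4k\Big\|\sum_j\eps_jr_{n_j}\Big\|_1\le\frac4{\sqrt k}.
\]

(2) Each $FP_j$ is a density, so $\|y_j\|\le4/k$. Proposition~\ref{prop:J}(2) gives $J(FP_j)=JF$. Thus $JF+y$ is the image of the density $\frac1k\sum_jFP_j(1+\eps_jr_{n_j})$. Finally, for each $i=1,\dots,k$, the function $\max_jP_j$ takes the value $2^i$ on a set of measure at least $2^{-i-1}$. By Proposition~\ref{prop:J}(3) with $m=m_k$, and by independence,
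\[
\|y\|\ge\frac1k\int_\Omega\max_jP_j\ge\frac12.\qedhere
\]
\end{proof}

\section{Type: Proof of Theorem~\ref{thm:type}}\label{s:type}

We write an isometric action of $V$ on a Banach space $E$ as $x\cdot w=\pi(x)w+b(x)$, where $\pi$ is a representation by linear isometries. Then $\|b(x)-b(x')\|=\|b(x-x')\|$. Moreover $b(x+x')=b(x)+\pi(x)b(x')$, and so
\begin{equation}\label{eq:sym}
\pi(x)b(x')-b(x')=\pi(x')b(x)-b(x).
\end{equation}
For a finitely supported probability measure $\nu$ on $V$, put $\nu\cdot w=\int x\cdot w\,d\nu(x)$. The map $w\mapsto\nu\cdot w$ is $1$-Lipschitz and commutes with the action.

The first two lemmas allow us to assume that $b$ is continuous.

\begin{lem}\label{lem:smooth}
Let $w\in E$ and let $\lambda$ be a finitely supported probability measure on $V$. Suppose that $\|x\cdot w\|\le R$ whenever $x$ is a sum of at most $n$ elements of the support of $\lambda$. Then the point $w'=(\frac12\delta_0+\frac12\lambda)^{*(n-1)}\cdot w$ satisfies
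\[
\int\|x\cdot w'-w'\|\,d\lambda(x)\le2\beta_n(E^*)R.
\]
\end{lem}

\begin{proof}
Sample $x_1,\dots,x_n$ independently from $\lambda$, and let $f(\eps)=(\sum_{i:\eps_i=1}x_i)\cdot w$. Then $\EE\,\eps_if(\eps)=\frac12(x_i\cdot w_i-w_i)$, where $w_i$ is the average of $f$ over $\{\eps_i=-1\}$. By \eqref{eq:rad},
\[
\sum_i\|x_i\cdot w_i-w_i\|\le2n\beta_n(E^*)R.
\]
The point $w_i$ is independent of $x_i$ and has expectation $w'$. The claim follows from Jensen's inequality.
\end{proof}

\begin{lem}\label{lem:cont}
Consider a controlled action on a space $E$ of nontrivial type, and let $s>0$. For the induced action on the ultrapower of $E$, there is a point $o$ such that $\|o\|\le\omega(s)$ and $\|x\cdot o-o\|\to0$ as $\|x\|\to0$.
\end{lem}

\begin{proof}
Put $s_n=2^{-n}s/n$ and $\gamma_n=2\beta_n(E^*)\omega(s)+1/n$. By (T1), $\gamma_n\to0$. Let $W_n$ be the convex set of all points $\nu\cdot0$ with $\nu$ supported in the ball of radius $2^{-n}s$. Let $D$ be a finite subset of the ball of radius $s_n$.

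By Lemma~\ref{lem:smooth}, every convex combination of the functions $w\mapsto\|x\cdot w-w\|$, $x\in D$, takes a value at most $\gamma_n-1/n$ on $W_n$. These finitely many functions are convex. By the minimax theorem, there is a single point of $W_n$ at which all of them are at most $\gamma_n$.

Exhaust $V$ by finite sets $D_1\subset D_2\subset\cdots$. For $n\le N$, let $\nu_{n,N}\cdot0$ be the point just obtained for $D=\{x\in D_N:\|x\|\le s_n\}$, and put $o_N=(\nu_{1,N}*\dots*\nu_{N,N})\cdot0$. The convolution is supported in the ball of radius $s$, so $\|o_N\|\le\omega(s)$. Further averaging does not increase displacements, so $\|x\cdot o_N-o_N\|\le\gamma_n$ whenever $x\in D_N$, $n\le N$ and $\|x\|\le s_n$. Take $o=(o_N)_N$.
\end{proof}

The next lemma is a form of the theorem on $k$-structures of Davis, Johnson and Lindenstrauss \cite{DJL}, which builds on ideas of Brunel and Sucheston \cite{BS}. We include a proof.

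\begin{lem}\label{lem:DJL}
Let $W$ be the space of finitely supported real measures on $\R^K$, equipped with a seminorm. Suppose that the seminorm is unchanged when an increasing bijection of $\R$ is applied to any one coordinate. Suppose also that, for some $R>0$,
\[
R^{-1}|\alpha(I)|\le\|\alpha\|\le R\sum_{t\in\R^K}|\alpha(\{t\})|
\]
for all $\alpha\in W$ and all boxes $I=\prod_i(a_i,b_i]$. Then $\beta_K(W)=1$.
\end{lem}

\begin{proof}
Let $\mathcal M_n$ be the set of finitely supported measures $\mu$ on $\R$ for which there are $t_0<\dots<t_n$ such that the numbers $\mu((t_{j-1},t_j])$ are $\pm1$ with alternating signs. Put
\[
\kappa_n=\inf\{\|\mu_1\otimes\dots\otimes\mu_K\|:\mu_1,\dots,\mu_K\in\mathcal M_n\}.
\]
Then $R^{-1}\le\kappa_n\le Rn^K$, so $\kappa_n$ does not grow exponentially. Given $\delta\in(0,1)$, we can therefore find $n\ge2$ and $\mu_i\in\mathcal M_n$ such that $\kappa=\|\bigotimes_i\mu_i\|$ satisfies $\kappa_{n-1}\ge(1-\delta)\kappa$.

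The points $t_0,\dots,t_n$ associated with $\mu_i$ cut its support into consecutive blocks numbered $0,\dots,n+1$. Let $\mu_i^0$ be an order-preserving copy of $\mu_i$ whose $j$-th block lies in $(2j,2j+1)$, and let $\mu_i^1$ be its translate by $1$. The intervals $(2j,2j+2]$ show that $\frac12(\mu_i^0+\mu_i^1)\in\mathcal M_{n-1}$. The intervals $(2j+1,2j+3]$, $1\le j\le n-1$, show that $\frac12(\mu_i^0-\mu_i^1)\in\mathcal M_{n-1}$. Hence, for all signs $\eps$,
\[
\Big\|\bigotimes_{i=1}^K(\mu_i^0+\eps_i\mu_i^1)\Big\|\ge2^K(1-\delta)\kappa.
\]
Expanding the product gives $2^K$ terms, each of seminorm $\kappa$. Let $\alpha_i$ be the tensor with $\mu_i^1$ in position $i$ and $\mu_l^0$ in every other position $l$. By the triangle inequality, $\|\sum_i\eps_i\alpha_i\|\ge(K-2^K\delta)\kappa$ for all $\eps$. Now let $\delta\to0$.
\end{proof}

We now compare the two orders in Lemma~\ref{lem:orders}. Fix $F$, $k$ and the signs in \eqref{eq:y}. For $0\le j\le k$, let $O_j$ be the following ordering of the variables:
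\[
m_1,n_1,m_2,n_2,\dots,m_j,n_j,\quad m_{j+1},m_{j+2},\dots,m_k,\quad n_k,n_{k-1},\dots,n_{j+1}.
\]
Thus $O_k$ and $O_0$ are the orders in parts (1) and (2) of Lemma~\ref{lem:orders}, and $O_{j-1}$ arises from $O_j$ by moving $n_j$ to the end. For a bounded function $g\colon V\to\R$, define
\[
\langle j_1,\dots,j_r\rangle=\Lim g(y^1+\dots+y^r).
\]
Here each $y^i$ is a copy of $y$ with its own $2k$ variables. These are listed in the order $O_{j_i}$, and they precede the variables of $y^{i+1}$. The empty bracket is $g(0)$. We abbreviate a string of $r$ zeros by $0^r$.

\begin{lem}\label{lem:nil}
Let $\pi$ be a representation of $V$ by linear isometries of a Banach space $E$ with $\beta_K(E)<1$. Let $g(x)=\ell(\pi(x)v)$, where $v\in E$ and $\ell\in E^*$. Then, for every $r\ge0$,
\[
\sum_{S\in\{0,1\}^K}(-1)^{|S|}\langle kS_1,\dots,kS_K,0^r\rangle=0.
\]
\end{lem}

\begin{proof}
Fix $j_1,\dots,j_K\in\{1,\dots,k\}$ and put
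\[
\Gamma(S)=\langle j_1-1+S_1,\dots,j_K-1+S_K,0^r\rangle,\qquad c=\sum_S(-1)^{|S|}\Gamma(S).
\]
By telescoping in each entry, it suffices to show that $c=0$.

For $i\le K$, call the variable $n_{j_i}$ of $y^i$ its \emph{pivot}. Call the variables before and after the pivot in $O_{j_i}$ its \emph{head} and its \emph{tail}. The summand $y^i_{j_i}$ depends only on the head and the pivot. We denote it by $x^i(n)$ when the pivot has the value $n$. The remainder $y^i-y^i_{j_i}$ depends only on the head and the tail.

Let $\alpha$ be a measure supported on a finite set $T_1\times\dots\times T_K\subset\R^K$. Introduce a variable $n_{i,a}$ for each $i\le K$ and $a\in T_i$, and put
\[
\|\alpha\|=\Lim\Big\|\sum_t\alpha(\{t\})\,\pi\big(x^1(n_{1,t_1})+\dots+x^K(n_{K,t_K})\big)v\Big\|.
\]
The variables are listed as follows: the head of $y^1$, the $n_{1,a}$ by increasing $a$, the head of $y^2$, the $n_{2,a}$ by increasing $a$, and so on. Enlarging the sets $T_i$ does not change the value. We obtain a seminorm with the invariance required in Lemma~\ref{lem:DJL}. It is at most $\|v\|\sum_t|\alpha(\{t\})|$, and its constant $\beta_K$ is at most $\beta_K(E)<1$.

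Let $e\in\R^K$. For each $i\le K$, insert the tail of $y^i$ into the list, after its head and the $n_{i,a}$ with $a\le e_i$, and before all later variables. Append the variables of $y^{K+1},\dots,y^{K+r}$, each group in the order $O_0$. Apply the functional
\[
\ell\circ\pi\Big(\sum_{i\le K}(y^i-y^i_{j_i})+\sum_{i>K}y^i\Big)
\]
to the vector in the definition of $\|\alpha\|$, and take $\Lim$. The term indexed by $t$ involves just one pivot for each $i$, and this pivot precedes the $i$-th tail exactly when $t_i\le e_i$. Therefore
\[
\Big|\sum_t\alpha(\{t\})\,\Gamma\big(\mathbf 1_{t_1\le e_1},\dots,\mathbf 1_{t_K\le e_K}\big)\Big|\le\|\ell\|\,\|\alpha\|.
\]
Take the alternating sum as $e$ runs over the corners of a box $I=\prod_i(a_i,b_i]$. A point $t\in I$ contributes $c\,\alpha(\{t\})$, and the contributions of a point $t\notin I$ cancel in pairs. Hence $|c|\,|\alpha(I)|\le2^K\|\ell\|\,\|\alpha\|$. If $c\ne0$, this contradicts Lemma~\ref{lem:DJL}.
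\end{proof}

It follows that one can always take a long step inside $\CC$ which $\pi$ hardly notices.

\begin{prop}\label{prop:step}
Consider a controlled action on a space $E$ of type $q>1$ such that $b(x)\to0$ as $\|x\|\to0$. Put $C_0=C_E\,\omega(8)$. Let $x\in\CC$, $L\in\NN$, $\delta>0$ and $d_1,\dots,d_l\in V$. Then there is $y\in V$ such that
\begin{equation}\label{eq:step}
\|y\|\ge\tfrac12,\qquad x+y\in\CC,\qquad\|b(2Ly)\|\le C_0L^{1/q},
\end{equation}
and $\|\pi(y)b(d_i)-b(d_i)\|\le\delta$ for all $i$.
\end{prop}

\begin{proof}
Let $\mathcal B$ be the set of all $y$ satisfying \eqref{eq:step}. Write $x=JF$ with $F$ a density, and let $k$ be a multiple of $L$.

We first choose the signs in \eqref{eq:y}. Fix values of the variables as in Lemma~\ref{lem:orders}(2). Divide the vectors $\frac1kJ(FP_jr_{n_j})$ into $L$ groups of equal size, with sums $Y_1,\dots,Y_L$, so that $\|Y_a\|\le4/L$. The function $\eps\mapsto b(L\sum_a\eps_aY_a)$ changes by at most $\omega(8)$ when one sign is changed. By (T2) and Lemma~\ref{lem:orders}(2), some choice of signs in \eqref{eq:y} gives $y\in\mathcal B$. There are only finitely many choices, so one of them satisfies $\Lim\mathbf 1_{y\in\mathcal B}=1$ for the order $O_0$. Fix such a choice for each $k$. In particular, $\mathcal B\ne\varnothing$.

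Let $\pi$ act diagonally on the $\ell_q$-sum $E'$ of $l$ copies of $E$, which has type $q$. Put $v=(b(d_1),\dots,b(d_l))$, and fix $K$ with $\beta_K(E')<1$. By \eqref{eq:sym} and the continuity of $b$,
\[
\gamma_k:=\sup\{\|\pi(y)v-v\|:\|y\|\le4/\sqrt k\}\longrightarrow0.
\]

We claim that $v$ lies in the closed convex hull of $\{\pi(y)v:y\in\mathcal B\}$. Otherwise there are $\theta>0$ and a functional $\ell$ of norm one such that $g(y)=\ell(\pi(y)v)$ is at most $g(0)-\theta$ on $\mathcal B$. For this $g$ and for each $k$, put $c_r^{(k)}=\langle0^r\rangle$. Then $|c_r^{(k)}|\le\|v\|$ and $c_1^{(k)}\le c_0^{(k)}-\theta$. By Lemma~\ref{lem:orders}(1), deleting an entry equal to $k$ changes a bracket by at most $\gamma_k$. So Lemma~\ref{lem:nil} gives
\[
\Big|\sum_{i=0}^K(-1)^i\binom Ki c^{(k)}_{r+K-i}\Big|\le K2^K\gamma_k\qquad(r\ge0).
\]
Let $k\to\infty$ along a subsequence on which every $c_r^{(k)}$ converges, say to $c_r$. The $K$-th differences of $(c_r)$ vanish, so $c_r$ is a polynomial in $r$. It is bounded, and hence constant. This contradicts $c_1\le c_0-\theta$ and proves the claim.

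Given $n$, choose a finitely supported probability measure $\lambda$ on $\mathcal B$ with $\|\int\pi(y)v\,d\lambda(y)-v\|\le n^{-2}$. Apply Lemma~\ref{lem:smooth} to the linear action $\pi$ and the point $w=v$. The resulting point $w'$ satisfies $\|w'-v\|\le1/n$, so
\[
\int\|\pi(y)v-v\|\,d\lambda(y)\le2\beta_n\big((E')^*\big)\|v\|+\frac2n.
\]
By (T1), this is less than $\delta$ for large $n$, so some $y\in\mathcal B$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Suppose that the theorem fails. By Proposition~\ref{prop:action}, there is a controlled action on a space of type $q>1$ with $\rho(t)>2\omega(s)$ for some $s,t>0$. Pass to the ultrapower, which again has type $q$, and move the origin to the point $o$ of Lemma~\ref{lem:cont}. This changes each displacement of the basepoint by at most $2\omega(s)$. Then precompose the action with multiplication by an integer greater than $2t$. We obtain an action on a space $E$ that satisfies the hypotheses of Proposition~\ref{prop:step} and has $c:=\rho(1/2)>0$.

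Let $T\in\NN$. Choose $L$ with $C_0L^{1/q}\le2L/T$, and put $\delta=1/(2LT^2)$. Start at any point of $\CC$ and apply Proposition~\ref{prop:step} $T$ times. This gives successive steps $d_1,\dots,d_T$ inside $\CC$, each as in \eqref{eq:step}. The vectors $v_i=b(d_i)$ satisfy $\|v_i\|\ge c$, and we can arrange that
\begin{equation}\label{eq:almost}
\|\pi(d_j)v_i-v_i\|\le\delta
\end{equation}
for $i<j$. By \eqref{eq:sym}, the same inequality holds for $i>j$.

Since $\CC$ has diameter at most $8$, the vector
\[
b(d_1+\dots+d_T)=\sum_{i=1}^T\pi(d_1+\dots+d_{i-1})v_i
\]
has norm at most $\omega(8)$. By \eqref{eq:almost}, it follows that $\|v_1+\dots+v_T\|\le\omega(8)+1$.

Consider the commuting contractions $A_j=\frac1{2L}\sum_{a=0}^{2L-1}\pi(ad_j)$. The vector $A_jv_j=b(2Ld_j)/(2L)$ has norm at most $1/T$, whereas $\|A_jv_i-v_i\|\le2L\delta=1/T^2$ for $i\ne j$. Given $S\subset\{1,\dots,T\}$, apply $\prod_{j\notin S}A_j$ to $v_1+\dots+v_T$. We find that
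\[
\Big\|\sum_{i\in S}v_i\Big\|\le\omega(8)+2.
\]
Now \eqref{eq:rad}, applied to $f(\eps)=\sum_i\eps_iv_i$, gives $c\le\beta_T(E^*)(2\omega(8)+4)$. By (T1), this is false for large $T$.
\end{proof}

\section{Nonpositive curvature: Proofs of Theorem~\ref{thm:cat} and Corollary~\ref{cor:main}}\label{s:cat}

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
By Proposition~\ref{prop:action}, it suffices to consider a controlled action on a space $Z$ with the property \eqref{eq:CN}, and to rule out that $c:=\rho(t)-2\omega(s)>0$. We may assume that $t$ is an integer.

For $w\in Z$, put $\psi_w(x)=d(x\cdot w,w)^2$. Let $m$ be a point given by \eqref{eq:CN} for the pair $w$, $(x+x')\cdot w$. Then $d(x\cdot w,x'\cdot w)^2\le2d(x\cdot w,m)^2+2d(x'\cdot w,m)^2$, and \eqref{eq:CN} yields
\[
\psi_w(x+x')+\psi_w(x-x')\le2\psi_w(x)+2\psi_w(x').
\]
By induction, for any finite family $(x_a)$ in $V$,
\begin{equation}\label{eq:enflo}
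\EE\,\psi_w\Big(\sum_a\eps_ax_a\Big)\le\sum_a\psi_w(x_a).
\end{equation}

Let $l$ be an even integer, and put $N=2^l$, $T=N^{3/2}$ and $n_j=j(l+1)$. Take $l$ so large that $4tN^{-1/4}\le s$. For $j\ge1$, let $\mathcal R_j$ be the set of the $N$ products $\prod_{n_{j-1}<m<n_j}(1\pm\xi_m)$. These functions take only the values $0$ and $N$, and their supports partition $\Omega$. We shall choose $R_j\in\mathcal R_j$ successively, and we put
\[
F_j=R_1\cdots R_j,\qquad d_j=\frac tN\,J(F_jr_{n_j}).
\]
Whatever the choices, Proposition~\ref{prop:J}(2) gives $J(F_ir_{n_i})=J(F_jr_{n_i})$ for $i\le j$. As in Lemma~\ref{lem:orders}(1), it follows that
\begin{equation}\label{eq:ray}
\Big\|\sum_{i\le j}\eps_id_i\Big\|\le\frac{4t\sqrt j}N\le s\qquad\text{for all $j\le T$ and all signs }\eps.
\end{equation}
Together with the $R_j$ we construct points $w_j\in Z$, starting from $w_0=z$, such that
\begin{equation}\label{eq:ind}
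d(w,w_j)^2+\frac{jc^2}{4N}\le\EE\,d\Big(w,\Big(\sum_{i\le j}\eps_id_i\Big)\cdot z\Big)^2\qquad\text{for all }w\in Z.
\end{equation}

Suppose that this has been done for $j-1$, where $j\le T$. Taking $w=z$ and using \eqref{eq:ray}, we get $d(z,w_{j-1})\le\omega(s)$. Hence $\psi_{w_{j-1}}(x)\ge c^2$ whenever $\|x\|\ge t$. For $R\in\mathcal R_j$, let $x_R=\frac{2t}NJ(F_{j-1}R\,r_{n_j})$. By Proposition~\ref{prop:J}(3) with $k=1$, every signed sum of all the $x_R$ has norm at least $2t$. By \eqref{eq:enflo}, some $R$ satisfies $\psi_{w_{j-1}}(x_R)\ge c^2/N$. Let $R_j$ be this function, so that $x_R=2d_j$.

Let $w_j$ be given by \eqref{eq:CN} for the two points $(\pm d_j)\cdot w_{j-1}$. Then, for all $w$,
\[
d(w,w_j)^2+\frac{c^2}{4N}\le\tfrac12d\big((-d_j)\cdot w,w_{j-1}\big)^2+\tfrac12d\big(d_j\cdot w,w_{j-1}\big)^2.
\]
Applying the inductive hypothesis at $(\pm d_j)\cdot w$ gives \eqref{eq:ind}.

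For $j=T$ and $w=z$, we obtain $c^2\sqrt N/4\le\omega(s)^2$. This is false for large $l$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $M$ be $\PP_p(\R^2)$ or the space of finite diagrams on $(\R^2_{\ge0},\Delta)$. Both spaces are separable, and both are geodesic, as one sees by moving mass along segments. In particular, every uniformly continuous map on $M$ is controlled. A coarse embedding has unbounded $\rho_\Phi$, and a uniform embedding has $\rho_\Phi(1)>0=\inf_s\omega_\Phi(s)$. So Theorems~\ref{thm:type} and~\ref{thm:cat} exclude targets of nontrivial type and $\CAT$ targets.

Let $E$ be a Banach lattice of finite cotype, which we may take to be separable. Then $E$ is $r$-concave for some $r<\infty$, and it can be represented as a lattice of functions on a probability space $S$ \cite[Sections 1.b and 1.f]{LT}. Let $E'$ be the lattice of functions $g$ on $S\times\R$ with norm $\|\int_\R|g(\cdot,a)|^2\,da\|_E^{1/2}$. It is $2$-convex and $2r$-concave, and so has type $2$ \cite[Section 1.f]{LT}. The map $\Psi\colon E\to E'$ given by $\Psi(f)(w,a)=\mathbf 1_{a<f(w)}-\mathbf 1_{a<0}$ satisfies $\|\Psi(f)-\Psi(f')\|=\|f-f'\|^{1/2}$. An embedding into $E$ would thus give one into $E'$, which we have excluded.
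\end{proof}

\section{Reflexivity: Proof of Theorem~\ref{thm:refl}}\label{s:refl}

A metric space is \emph{stable} if $\lim_n\lim_md(a_n,b_m)=\lim_m\lim_nd(a_n,b_m)$ for all bounded sequences and all choices of non-principal ultrafilters for $n$ and $m$. Kalton \cite[Theorem 2.1]{K} proved that every stable metric space embeds coarsely and uniformly into a reflexive Banach space. The next lemma holds for any non-principal ultrafilter.

\begin{lem}\label{lem:stable}
Let $X$ be proper and let $(\tau_m)$ be a bounded sequence in $\DD_p(X,A)$. Then there are $\tau\in\DD_p(X,A)$ and $c\ge0$ such that $\lim_md_p(\sigma,\tau_m)^p=d_p(\sigma,\tau)^p+c$ for all $\sigma\in\DD_p(X,A)$.
\end{lem}

\begin{proof}
Suppose that $|\tau_m|\le R$. List the points $y_{m,1},y_{m,2},\dots$ of $\tau_m$ by non-increasing distance to $A$, padding with points of $A$ if necessary. Then $d(y_{m,i},A)\le Ri^{-1/p}$. Since $X$ is proper, for each $i$ the sequence $(y_{m,i})_m$ either has an ultralimit $y_i\in X$ or tends to infinity along the ultrafilter. Let $\tau$ consist of the points $y_i$ that exist. By considering finite partial sums, we see that $c:=\lim_m|\tau_m|^p-|\tau|^p\ge0$.

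Finite diagrams are dense, so we may assume that $\sigma$ is finite. Let $g(x,y)$ be the positive part of $d(x,A)^p+d(y,A)^p-d(x,y)^p$. For every $\tau'\in\DD_p(X,A)$,
\begin{equation}\label{eq:gain}
d_p(\sigma,\tau')^p=|\sigma|^p+|\tau'|^p-\sup_\gamma\sum_{(x,y)\in\gamma}g(x,y),
\end{equation}
where $\gamma$ ranges over the partial matchings between $\sigma$ and $\tau'$.

Fix $x\in\sigma$. On $\{y:d(y,A)\le R\}$, the function $g(x,\cdot)$ is continuous and has bounded support. It tends to zero uniformly as $d(y,A)\to0$, because $d(x,y)\ge d(x,A)-d(y,A)$. Hence $g(x,y_{m,i})$ converges along the ultrafilter, uniformly in $i$. The limit is $g(x,y_i)$ if $y_i$ exists, and zero otherwise. The sums in \eqref{eq:gain} have a bounded number of terms, so the supremum for $\tau_m$ converges to the supremum for $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:refl}]
Apply Lemma~\ref{lem:stable} to bounded sequences $(\sigma_n)$ and $(\tau_m)$, obtaining pairs $(\sigma,c)$ and $(\tau,c')$. Both iterated limits of $d_p(\sigma_n,\tau_m)^p$ equal $d_p(\sigma,\tau)^p+c+c'$. Thus $\DD_p(X,A)$ is stable, and Kalton's theorem applies.
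\end{proof}

\end{document}
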